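\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{eg}{Example}[section]
\newcommand{\R}{\mathsf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\tC}{\tilde C}

\begin{document}

\title{The Rate of Secure Two-Party Sampling Is Uncomputable, Even When the Target Is Oblivious Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In secure two-party sampling, Alice and Bob hold independent samples of a pair of correlated random variables, the set up, and use unlimited communication to turn them securely into samples of another pair. Prabhakaran and Prabhakaran bounded the best rate of such a conversion by a single-letter expression and asked whether their bound is tight. We show that no computable expression gives this rate. This holds for finite set ups with rational probabilities, for honest-but-curious parties, and for the most basic target, one-out-of-two oblivious transfer (OT) of single bits. No algorithm finds the number of OTs extractable per sample even to within a fixed additive constant, and it is undecidable whether that number equals the mutual information of the set up.

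The main tool is a rigidity theorem for set ups made of OTs that are present or absent according to a word known only to Bob. Any protocol that converts all the mutual information of such set ups into OTs, however interactive, must arrange the samples in a combinatorial pattern. We design set ups whose patterns are the approximate solutions of a system of constraints on permutations. The existence of such solutions is undecidable by the work of Bowen, Chapman, Lubotzky and Vidick on the Aldous--Lyons conjecture.
\end{abstract}

\section{Introduction}

How much secure computation can be obtained from a pair of dependent random variables $(X,Y)$? Feasibility is well understood~\cite{Kilian88,Kilian00}, and efficiency has been the subject of a long series of information-theoretic bounds~\cite{Beaver96,DodisMi99,WolfWu08,WinklerWu10,AhlswedeCs13}. Prabhakaran and Prabhakaran~\cite{PP10,PP14} extended the common information of G\'acs and K\"orner~\cite{GacsKo73} to a three-dimensional region, later named the region of tension. They derived from it an upper bound on the rate at which any set up can be securely converted into any target, and asked whether this bound is tight. The larger goal behind their question is a formula for the rate that can be evaluated.

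We show that there is no such formula. Let $\R(X;Y)$ be the number of bit OTs that can be extracted per sample of $(X,Y)$. Then $\R$ is not computable, and every computable upper bound on it fails to be tight for infinitely many set ups (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).

A small example shows the mechanism. Suppose each sample gives Bob two uniform bits, a \emph{name} and a \emph{pointer}. The name is the choice bit of an OT. The sample has a second OT that is delivered to Bob only if the name is $0$, and a third that is delivered only if the pointer is $1$. Bob could tell Alice which OTs were delivered, but that would reveal the name and spoil the first OT. He can do better by ordering the samples so that the pointer of sample $x$ equals the name of sample $\pi(x)$, for a public permutation $\pi$. Exactly one of the third OT of $x$ and the second OT of $\pi(x)$ is then delivered, and the two can be merged without Alice learning which. No mutual information is wasted.

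With several pointers, and OTs whose delivery depends on two pointers at once, such a merging is possible only if the permutations satisfy prescribed relations. The difficulty is to prove that no other protocol avoids waste, since a protocol may use long codes and any number of rounds. Section~\ref{sec:gated} proves this. Section~\ref{sec:comp} encodes the halting problem in the relations.

\section{Lossless Extraction from Gated Set Ups}\label{sec:gated}

\subsection{Characterization}

We use the model of~\cite{PP10}, with statistical security as in~\cite{PP14}. The parties are honest but curious, have private coins, and exchange any finite number of messages. A party's \emph{view} consists of its samples, its coins and the transcript $T$, and so determines its output. Logarithms are to base $2$.

In one OT, Alice gets uniform bits $(K_0,K_1)$ and Bob gets an independent uniform bit $C$ together with $K_C$. Let $(U^*,V^*)$ be $m$ independent OTs. A protocol with views $(A,B)$ and outputs $(U,V)$ produces $m$ OTs with \emph{error} $\epsilon$ if there are randomized maps $S_A,S_B$ such that
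\[
(U,V)\approx(U^*,V^*),\qquad (A,V)\approx(S_A(U^*),V^*),\qquad (U,B)\approx(U^*,S_B(V^*)),
\]
each to within $\epsilon$ in total variation. The rate $\R(X;Y)$ is the supremum of $\liminf m/n$ over sequences of protocols that use $n\to\infty$ samples of $(X,Y)$ and have error tending to $0$. It is known that $\R(X;Y)\le I(X;Y)$~\cite{WolfWu08,WinklerWu10,PP14}. We call the set up \emph{lossless} if equality holds.

\begin{defn}
A \emph{gate system} $\G$ consists of integers $k\ge\nu\ge0$ and a nonempty finite list $(E_s)_{s\in\mathcal S}$ of nonempty subsets of $\{0,1\}^k$, with repetitions allowed. For $L\ge1$, one sample of the set up $P(\G,L)$ is generated as follows.
\begin{itemize}
\item Bob gets a uniform \emph{control word} $z\in\{0,1\}^k$. Its first $\nu$ bits are called \emph{names}.
\item For each name, Alice gets two fresh uniform bits, and Bob gets the one selected by that name.
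\item For each $(s,l)\in\mathcal S\times[L]$, Alice gets two fresh uniform bits. If $z\in E_s$, Bob gets a fresh uniform choice bit and the bit of Alice that it selects. Otherwise he gets nothing.
\end{itemize}
\end{defn}
The mutual information of $P(\G,L)$ is the rational number $\nu+L\sum_s|E_s|/2^k$.

Given control words $Z=(Z_1,\dots,Z_n)$, we call each $x\in[n]$ a \emph{tile} and each $(x,s,l)\in[n]\times\mathcal S\times[L]$ a \emph{gate}. The gate is \emph{open} if $Z_x\in E_s$.

\begin{defn}
An \emph{$\eta$-packing} of $\G$ consists of integers $n,L\ge1$, an arbitrary distribution for $Z=(Z_1,\dots,Z_n)$, and a fixed partition of the gates into classes, such that:
\begin{enumerate}
\item[(P1)] the $\nu n$ names have joint entropy at least $(\nu-\eta)n$;
\item[(P2)] for a uniformly random tile $x$, the law of $Z_x$ is within $\eta$ of uniform;
\item[(P3)] $\sum_{c}\E|O_c-1|\le\eta Ln$, where $O_c$ is the number of open gates in class $c$.
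\end{enumerate}
A \emph{perfect packing} is a $0$-packing with $L=1$.
\end{defn}

The main result of this section ties protocols to packings. It is proved in Section~\ref{sec:proof}.

\begin{thm}\label{thm:rigid}
Let $\G$ be a gate system.
\begin{enumerate}
\item[(a)] If $\G$ has a perfect packing, then $P(\G,L)$ is lossless for every $L$.
\item[(b)] If $P(\G,L)$ is lossless for infinitely many $L$, then $\G$ has an $\eta$-packing for every $\eta>0$.
\end{enumerate}
\end{thm}

\subsection{The Role of Names}

\begin{eg}
If $\nu=0$, Bob loses nothing by announcing his control words. The corresponding perfect packing has a deterministic $Z$ that lists every word once, and one class for each open gate. Closed gates may be put in any class.
\end{eg}

\begin{eg}
The set up in the introduction has $k=2$, $\nu=1$ and the events $\{z_1=0\}$ and $\{z_2=1\}$. Now (P1) forbids a deterministic $Z$. Let $N_1,\dots,N_n$ be independent uniform bits and $\pi$ a permutation without fixed points. Then $Z_x=(N_x,N_{\pi(x)})$ gives a perfect packing with classes of size two.
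\end{eg}

\subsection{Proof of Theorem~\ref{thm:rigid}}\label{sec:proof}

\subsubsection*{Part (a)}
Bob sorts the samples by what he received, as in Cr\'epeau's reduction~\cite{Crepeau87}. Let the perfect packing have $n_0$ tiles. Fix $\gamma>0$ and use $\lceil(1+\gamma)tn_0\rceil$ samples. Bob privately draws $t$ independent copies of the packing's $Z$. To each of the resulting $tn_0$ words he assigns a uniformly chosen unused sample with that control word, and he announces the list of sample indices. By (P2) and the law of large numbers, he runs out of samples with probability tending to $0$ as $t\to\infty$. Given the drawn words and success, the list is by symmetry a uniform sequence of distinct indices.

The OTs attached to the names of the listed samples are output unchanged. Their choice bits are independent and uniform by (P1). Each class of the packing occurs $tL$ times. For each occurrence, Alice draws a fresh output $(K_0,K_1)$. For every gate in it, with bits $(W_0,W_1)$, she sends $(K_0\oplus W_0,K_1\oplus W_1)$. Exactly one of these gates is open, and Bob outputs its choice bit $C$ together with $K_C$.

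Up to the vanishing failure probability, Alice sees only her own bits and an independent uniform list. Every transmitted bit that Bob does not decode is padded by a separate bit that he does not hold. Hence each view can be simulated from the corresponding output. Every OT delivered in a listed sample yields one output, so by (P2) there are $tn_0I(X;Y)$ outputs. Letting $\gamma\to0$ proves (a).

\subsubsection*{Part (b), consequences of losslessness}
First fix an $L$ for which the set up is lossless. Let $X,Y$ now denote all $n$ samples. Take protocols with $n\to\infty$, $\epsilon\to0$ and $m=I(X;Y)-o(n)$. By truncation we may assume that each has a bounded number of rounds. Write
\[
U=(K_{i,0},K_{i,1})_{i\le m},\qquad V=(C,\hat K),\qquad K_c=(K_{i,c_i})_{i\le m},\qquad \Delta=(K_{i,0}\oplus K_{i,1})_{i\le m},
\]
and let a bar denote bitwise complement. Security implies three facts:
\begin{itemize}
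\item $\hat K=K_C$ except with probability $\epsilon$;
\item $(A,C)$ is within $2\epsilon$ of $A$ paired with an independent uniform string;
\item $(B,\Delta)$ is within $2\epsilon$ of $B$ paired with an independent uniform string.
\end{itemize}
A change of $O(\epsilon)$ in a joint law changes any conditional entropy of an $O(n)$-bit variable by $o(n)$. We use this without comment.

For any function $Q$ of $(X,Y)$ we have the standard inequality
\begin{equation}\label{eq:mono}
I(A;B|T,Q)\le I(X;Y|Q).
\end{equation}
Indeed, each message is a function of its sender's current view, so conditioning on it cannot increase the conditional mutual information of the views.

The three facts give
\begin{equation}\label{eq:sec}
H(C|A)\ge m-o(n),\qquad H(U|B)\ge H(\Delta|B)\ge m-o(n).
\end{equation}
In particular $H(K_{\bar C}|T,C,K_C)\ge m-o(n)$. Since $(A,C)$ and $(A,\bar C)$ have nearly the same law, also $H(K_C|T,C)\ge m-o(n)$. Therefore
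\begin{equation}\label{eq:unif}
H(U,C|T)\ge 3m-o(n),\qquad I(U;V|T)\ge m-o(n).
\end{equation}
By \eqref{eq:mono}, $I(A;B|T)\le m+o(n)$. So the chain rule leaves
\begin{equation}\label{eq:tight}
I(A;B|T,U)=o(n),\qquad I(A;B|T,V)=o(n).
\end{equation}

The next lemma says that Bob's choice bits stay hidden and nearly independent. Its proof uses the symmetry of OT between the two parties~\cite{WolfWu06}.

\begin{lem}\label{lem:hidden}
For every function $Q$ of $Y$, $H(Q|A)\ge I(Q;X)-o(n)$.
\end{lem}
\begin{IEEEproof}
We have $I(X;Y|Q)=I(X;Y)-I(Q;X)$. Hence \eqref{eq:mono} and \eqref{eq:unif} give
\[
I(Q;U|T)=I(B;U|T)-I(B;U|T,Q)\ge I(Q;X)-o(n).
\]
Since $I(B;\Delta)=o(n)$, the same lower bound holds for $I(Q;U|T,\Delta)$.

Let $U'$ be $U$ with all the bits of $K_{\bar C}$ flipped. When $\hat K=K_C$, $U$ is a fixed function of $(V,\Delta)$, and $U'$ is the same function of $(V,\bar\Delta)$. So the laws of $(B,U)$ and $(B,U')$ are within $O(\epsilon)$, and the lower bound holds for $I(Q;U'|T,\Delta)$ too. The pair $(U,U')$ determines $C$, so by \eqref{eq:unif}
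\[
I(U;U'|T,\Delta)\le 2m-H(U,C|T,\Delta)=o(n).
\]
Consequently
\[
H(Q|T,U)\ge I(Q;U'|T,\Delta,U)\ge I(Q;U'|T,\Delta)-I(U;U'|T,\Delta)\ge I(Q;X)-o(n).
\]
Finally, $H(Q|A)\ge H(Q|T,U)-o(n)$ by \eqref{eq:tight}.
\end{IEEEproof}

Let $Z$ be the control words, $\Op$ the set of open gates, and $J=(J_g)_{g\in\Op}$ their choice bits. Apply the lemma first to the names together with the bits they select, and then to $Q=Y$. This gives
\begin{equation}\label{eq:names}
H(\text{names}|A)\ge\nu n-o(n),\qquad H(Z,J|A)\ge m-o(n).
\end{equation}

\subsubsection*{Letting $L$ grow}
For each of the infinitely many lossless $L$, keep one protocol. Choose it with $n\ge L$ so large that $\epsilon\le1/L$ and all the $o(n)$ terms above are at most $n/L$. From now on, asymptotic notation refers to $L\to\infty$.

We have $m=\Theta(Ln)$, there are $O(m)$ gates, and $\E|\Op|=m+o(m)$. The control words have entropy $kn=o(m)$, so conditioning on them is harmless:
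\begin{equation}\label{eq:cond}
H(C|A,Z)\ge m-o(m),\qquad H(J|A,Z)\ge m-o(m).
\end{equation}
Let $X^\circ$ consist of the $|\Op|$ bits of Alice at open gates that Bob did \emph{not} select.

\begin{lem}\label{lem:unchosen}
$H(X^\circ|B)\ge m-o(m)$.
\end{lem}
\begin{IEEEproof}
Let $Q$ consist of $Z$ and all of Alice's bits at names and at open gates. Then $I(X;Y|Q)=0$, so by \eqref{eq:mono} $U$ and $V$ are independent given $(T,Q)$. Let $p_{i,v}=\Pr(C_i=v|T,Q)$. Let $e_{i,v}$ be the conditional error probability of the best guess of $K_{i,v}$ from $(T,Q)$. By the conditional independence,
\[
\E[p_{i,0}e_{i,0}+p_{i,1}e_{i,1}]\le\Pr(\hat K_i\ne K_{i,C_i})\le\epsilon.
\]
Since $(T,Q)$ is a function of $(A,Z)$, \eqref{eq:cond} and Pinsker's inequality give $\sum_{i,v}\E|p_{i,v}-\frac12|=o(m)$. Thus $\sum_{i,v}\E e_{i,v}=o(m)$, and Fano's inequality gives $H(U|T,Q)=o(m)$. By \eqref{eq:sec},
\[
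H(X^\circ|B)+\nu n\ge H(Q|B)\ge H(U|B)-H(U|T,Q)\ge m-o(m).
\]
\end{IEEEproof}

\subsubsection*{Two views of Bob for one view of Alice}
Let $d$ denote Hamming distance. Marton's inequality~\cite{Marton86} says that any law $\mu$ on $\{0,1\}^m$ can be coupled with the uniform law at expected distance at most $\sqrt{m(m-H(\mu))}$. Apply it to the law of $C$ given each value of $(A,Z)$. By \eqref{eq:cond}, we obtain an exactly uniform string $\tC$, independent of $(A,Z)$, with $\E d(C,\tC)=o(m)$.

To \emph{draw a view from} $(A,Z,\tC)$ means to draw $C$ from this coupling, and then $B$ from its law given $(A,Z,C)$. The resulting pair $(A,B)$ has its true law.

\begin{lem}\label{lem:lip}
Let $(A,Z)$ and $(A,Z')$ both have the true law. Let $(\tC,\tC')$ have uniform marginals and be independent of $(A,Z,Z')$. Draw views $B$ from $(A,Z,\tC)$ and $B'$ from $(A,Z',\tC')$ independently. Let $D$ be the number of gates that are open in both views with different choice bits. Then
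\[
\E D\le\E d(\tC,\tC')+o(m).
\]
\end{lem}
\begin{IEEEproof}
The view $B'$ reveals $D$ of the bits of $X^\circ$, so $H(X^\circ|B,B')\le\E|\Op|-\E D$. By Lemma~\ref{lem:unchosen},
\begin{equation}\label{eq:lower}
I(A;B'|B)\ge I(X^\circ;B'|B)\ge\E D-o(m).
\end{equation}
For an upper bound, put $\Xi=(\tC,\tC',Z,Z',C,C')$. Then
\[
I(A;B,B'|T)\le I(A;\Xi|T)+H(\hat K,\hat K'|\Xi)+I(A;B,B'|T,\Xi,\hat K,\hat K').
\]
We bound the three terms in turn.
\begin{itemize}
\item The first is at most $H(Z,Z')+H(C|\tC)+H(C'|\tC')=o(m)$.
\item Except with probability $2\epsilon$, $\hat K$ and $\hat K'$ agree wherever $C$ and $C'$ do. So the second is at most $m+\E d(\tC,\tC')+o(m)$.
\item Given $(A,Z,V)$, the view $B$ is independent of $(\Xi,B')$, and symmetrically for $B'$. So each of the two chain-rule terms of the third is at most $I(A;B|T,Z,V)\le I(A;B|T,V)$. This is $o(m)$ by \eqref{eq:tight}.
\end{itemize}
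Subtracting $I(A;B|T)\ge m-o(m)$ gives $I(A;B'|B)\le\E d(\tC,\tC')+o(m)$. Compare with \eqref{eq:lower}.
\end{IEEEproof}

We shall use the theorem of Friedgut, Kalai and Naor~\cite{FKN02}: if $G:\{0,1\}^m\to\{\pm1\}$ has Fourier weight at least $1-\delta$ in degree one, then $G(c)$ agrees with some $\pm(-1)^{c_i}$ outside a fraction $O(\delta)$ of the inputs. The implied constant is absolute.

\begin{lem}\label{lem:dict}
There are indices $i(A,Z,g)\in[m]$ and bits $u(A,Z,g)$ such that the expected number of open gates $g$ with $J_g\ne\tC_{i(A,Z,g)}\oplus u(A,Z,g)$ is $o(m)$.
\end{lem}
\begin{IEEEproof}
For each value of $(A,Z)$ and each open gate $g$, let $F(c)=\E[(-1)^{J_g}|A,Z,\tC=c]$. Let $\mu_g$ be the mean of $F$, and $1-\delta_g$ its Fourier weight in degree one. A bit whose $\pm1$ mean is $\mu$ has entropy at most $1-\mu^2/2$. So \eqref{eq:cond} gives $\E\sum_{g\in\Op}\mu_g^2=o(m)$.

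Apply Lemma~\ref{lem:lip} with $Z'=Z$, and with $\tC'$ obtained from $\tC$ by flipping each bit independently with probability $1/4$. Then
\[
\Pr(J_g\ne J'_g|A,Z)=\frac12-\frac12\sum_{S\subseteq[m]}2^{-|S|}\hat F(S)^2\ge\frac14+\frac{\delta_g}8-\frac{\mu_g^2}2 .
\]
Since $\E D\le m/4+o(m)$, we get $\E\sum_{g\in\Op}\delta_g=o(m)$.

Let $G$ be the sign of $F$, with ties broken arbitrarily. We have $|F|\le1$ and $\E F^2\ge1-\delta_g$, so both $\E|G-F|$ and $\E(G-F)^2$ are at most $\delta_g$. Hence $G$ has weight at most $4\delta_g$ outside degree one. The theorem of~\cite{FKN02} now supplies an index and a bit that predict $J_g$ with error probability $O(\delta_g)$.
\end{IEEEproof}

\subsubsection*{The packing}
By Lemma~\ref{lem:dict} and Fano's inequality, $H(J|A,Z)$ is at most $o(m)$ plus the expected number of distinct indices $i(A,Z,g)$, $g\in\Op$. By \eqref{eq:cond}, that expected number is $m-o(m)$.

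It remains to remove the dependence of the index on $Z$. Apply Lemma~\ref{lem:lip} with $\tC'=\tC$ and with $Z,Z'$ independent given $A$, so that $\E D=o(m)$. Suppose $g$ is open under both $Z$ and $Z'$ and has different indices under them. Then its two predicted choice bits differ with probability $1/2$. So the expected number of such gates is $o(m)$.

Let $q_{g,i}=\Pr(g\in\Op,\ i(A,Z,g)=i\mid A)$ and $q_g=\sum_iq_{g,i}$. Let $i(A,g)$ be an index that maximizes $q_{g,i}$. Then
\[
\E\sum_g\big(q_g-q_{g,i(A,g)}\big)^2\le\E\sum_g\Big(q_g^2-\sum_iq_{g,i}^2\Big)=o(m).
\]
There are $O(m)$ gates. So by Cauchy--Schwarz, the expected number of open gates with $i(A,Z,g)\ne i(A,g)$ is $o(m)$.

Put gate $g$ in class $i(A,g)$. In expectation, $m-o(m)$ of the $m$ classes contain an open gate, and there are $m+o(m)$ open gates. Hence $\sum_c\E|O_c-1|=o(Ln)$.

Now condition on $A=a$. This fixes a partition and a law for $Z$. Each of (P1)--(P3) holds with some least $\eta\ge0$ that depends on $a$, and each of these three values has mean $o(1)$. For (P3) this was just shown, and for (P1) it is \eqref{eq:names}. For (P2) it follows from the law of large numbers for the empirical distribution of $Z_1,\dots,Z_n$ and the convexity of total variation. Some $a$ therefore gives an $o(1)$-packing. This proves (b). \hfill$\blacksquare$

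\section{Application to Computability}\label{sec:comp}

\subsection{Background}

When communication is forbidden, secure reductions between correlations are known to be rigid~\cite{KhorasganiMaNg22,AgarwalEtAl22}. Bhushan, Misra, Narayanan and Prabhakaran~\cite{BhushanEtAl22} used a junta theorem to show that their existence is decidable. Lemma~\ref{lem:dict} is in the spirit of those results, with losslessness taking the place of the ban on communication. Undecidability is known elsewhere in information theory, for instance for network coding and conditional independence implication~\cite{Li22}. We are not aware of an earlier result of this kind for secure sampling rates.

Our source of undecidability is the following theorem. It was proved in the refutation of the Aldous--Lyons conjecture, by a strengthening of $\mathsf{MIP}^*=\mathsf{RE}$~\cite{MIPRE}.

\begin{thm}[Bowen, Chapman, Lubotzky, Vidick~\cite{BCLV}; Bowen, Chapman, Vidick~\cite{BCV}]\label{thm:BCLV}
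From a Turing machine $M$ one can compute a finite set $\W$ of words in a finitely generated free group, and a family $\D$ of subsets of $\W$, with the following properties. In an action of the free group on a finite nonempty set, say that a point $x$ \emph{passes} if $\{w\in\W:wx=x\}\in\D$.
\begin{itemize}
\item If $M$ halts, there is a finite action in which every point passes.
\item If $M$ does not halt, there is $\lambda>0$ such that in every finite action at least a fraction $\lambda$ of the points fail.
\end{itemize}
\end{thm}
This follows from Theorems 7.3 and 7.4 of~\cite{BCLV}, the latter being proved in~\cite{BCV}. A ``subgroup test'' there is a distribution over finitely many conditions of this form. We have taken the conjunction of those with positive probability.

\subsection{Uncomputability of the Rate}

\begin{thm}\label{thm:main}
From a Turing machine $M$ one can compute a gate system $\G_M$ with the following properties. If $M$ halts, then $P(\G_M,L)$ is lossless for every $L$. If $M$ does not halt, then $P(\G_M,L)$ is lossless for only finitely many $L$.
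\end{thm}

The proof occupies Sections~\ref{sec:perm}--\ref{sec:sound}. Call a real function of set ups \emph{computable from above} if an algorithm, given a set up, lists rationals whose infimum is the value of the function. Every computable function has this property.

\begin{corol}\label{cor:main}
Consider set ups with finite alphabets and rational probabilities.
\begin{enumerate}
\item Every upper bound on $\R$ that is computable from above is strictly larger than $\R$ for infinitely many set ups.
\item For no constant $c$ is there an algorithm that computes $\R(X;Y)$ to within $\pm c$.
\item It is undecidable whether $\R(X;Y)=I(X;Y)$.
\end{enumerate}
\end{corol}
\begin{IEEEproof}
By Theorem~\ref{thm:main}, $M$ runs forever if and only if some $P(\G_M,L)$ is not lossless. The machines that run forever cannot be enumerated. Hence neither can the pairs $(M,L)$ for which $P(\G_M,L)$ is not lossless. This gives 3).

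Suppose a bound as in 1) were tight with finitely many exceptions. We could hard-wire the exceptions, and enumerate the remaining such pairs by waiting for a listed rational to drop below the mutual information. This gives 1).

A set up made of $t$ independent copies of $(X,Y)$ has rate $t\R(X;Y)$. So an algorithm as in 2) would compute $\R$ to any accuracy, contradicting 1).
\end{IEEEproof}

The bound of~\cite{PP10,PP14} is computable from above, because its auxiliary variable has a bounded alphabet. Part 1) therefore applies to it. It applies equally to any refinement that optimizes an entropy expression over auxiliary variables with computably bounded alphabets, and to the infimum of any effective list of such bounds.

\subsection{From Machines to Permutation Systems}\label{sec:perm}

A \emph{permutation system} is a finite set of symbols, including a symbol $e$, with finitely many constraints. An \emph{assignment} interprets the symbols as permutations of a finite nonempty set, with $e$ the identity. The constraints are of two kinds.
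\begin{itemize}
\item A \emph{product} $gh=f$ holds at $x$ if $g(h(x))=f(x)$.
\item An \emph{exclusion} $\{g,h\}$ holds at $x$ if exactly one of $g,h$ fixes $x$.
\end{itemize}
The \emph{error} of an assignment is the fraction of points at which some constraint fails. We always include the products $ge=g$ and $eg=g$ for every symbol $g$.

\begin{lem}\label{lem:perm}
From $M$ one can compute a permutation system that has an assignment of error $0$ if $M$ halts, and whose assignments have error bounded away from $0$ otherwise.
\end{lem}
\begin{IEEEproof}
Take $\W,\D$ from Theorem~\ref{thm:BCLV}. Introduce symbols for the generators, their inverses, and the prefixes of the words in $\W$, with the products that define them. For each $w\in\W$ add symbols $w^-,w^+$ and the exclusions $\{w,w^-\}$ and $\{w^-,w^+\}$. For each subset $F\subseteq\W$ outside $\D$, use further symbols and products to define
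\[
f_F=\prod_{w\in F}w^+\prod_{w\in\W\setminus F}w^-,
\]
and add the exclusion $\{f_F,e\}$.

Suppose every point of an action on $\Omega$ passes. Let the group act on the first factor of $\Omega\times\{0,1\}^{\W}$. At a point over $x\in\Omega$, let $w^-$ flip bit $w$ if $wx=x$, and let $w^+$ flip bit $w$ if $wx\ne x$. In the other cases they do nothing. The two exclusions for $w$ hold. The permutation $f_F$ flips the bits in the symmetric difference of $F$ and $\{w:wx=x\}$. This set is nonempty because $F\notin\D$. So the error is $0$.

Conversely, take assignments with error $o(1)$, and the actions defined by the generator symbols. Permutations preserve the uniform measure. So at all but $o(1)$ of the points, all constraints hold and each defined symbol agrees with the word that defines it. At such a point $x$, put $F=\{w:wx=x\}$. Then $w^+$ fixes $x$ for $w\in F$, and $w^-$ fixes $x$ for $w\notin F$. If $F\notin\D$, then $f_F$ would fix $x$, violating its exclusion. So $x$ passes, and $M$ must halt.
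\end{IEEEproof}

\subsection{From Permutation Systems to Gates}

We now define $\G_M$. The control word has $\nu=3$ names, one of each \emph{sort} $1,2,3$. Its other coordinates are called \emph{pointers}. Each pointer has a sort, and the pointers are grouped in \emph{blocks}. A \emph{link} is a pair $(p,q)$ of pointers in one block, with $p$ of smaller sort than $q$. An \emph{equation} is a formal equality with one link on each side, or two links on each side. The blocks and equations are as follows.
\begin{enumerate}
\item For each symbol $g$ and each $ij\in\{12,23,13\}$, there is a block of two pointers of sorts $i$ and $j$. They form a link called $g^{ij}$.
\item For each product $gh=f$, there is a block $p_1,p_2,p_3$ of sorts $1,2,3$, with the equations
\[
(p_1,p_2)=h^{12},\qquad(p_2,p_3)=g^{23},\qquad(p_1,p_3)=f^{13}.
\]
\item For each exclusion $\{g,h\}$, there is a block $p,q,q'$ of sorts $1,2,2$, and a further block forming a link $\ell$ of sorts $1,2$. The equations are
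\[
(p,q)=g^{12},\qquad(p,q')=h^{12},\qquad g^{12}+h^{12}=e^{12}+\ell.
\]
\end{enumerate}
Number the pointers $p=1,\dots,r$ and the equations $t=1,2,\dots$. Write $z_p$ for the bit of pointer $p$. The list of events has three parts.
\begin{itemize}
\item \emph{Link gates.} For each link $(p,q)$ on the left of equation $t$, take $3^t$ copies of $\{z_p=z_q\}$. For each link $(p,q)$ on the right, take $3^t$ copies of $\{z_p\ne z_q\}$. Let $w_0$ be the total number of these events.
\item \emph{Pointer gates.} For each pointer $p$, take $w_p$ copies of $\{z_p=1\}$, where
\[
w_p=4r^2w_0\big((r+1)^{r+1}+(r+1)^p\big).
\]
\item \emph{Name gates.} For each sort $\sigma$, take $\sum_{p\text{ of sort }\sigma}w_p$ copies of the event that the name of sort $\sigma$ is $0$.
\end{itemize}
The weights have the following property for integers $n_p\ge0$:
\begin{equation}\label{eq:digits}
\sum_pn_pw_p=\sum_{p\text{ of sort }\sigma}w_p\quad\Longrightarrow\quad n_p=\mathbf 1[p\text{ has sort }\sigma]\ \text{ for all }p.
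\end{equation}
To see this, divide by $4r^2w_0$. The right side is then less than $(r+1)^{r+2}$, so $\sum_pn_p\le r$. Both sides are thus expansions in base $r+1$, and their digits agree.

\begin{lem}\label{lem:complete}
If the permutation system has an assignment of error $0$, then $\G_M$ has a perfect packing.
\end{lem}
\begin{IEEEproof}
Let the assignment act on $\Omega$, and number the blocks $u=1,\dots,b$. The tiles are the pairs $(x,j)\in\Omega\times\mathbb Z_{b+1}$. All names are independent uniform bits. In tile $(x,j)$, each pointer of block $u$ copies the name of its own sort from a tile $(y,j+u)$. The points $y$ for the pointers of a block are:
\begin{itemize}
\item $(x,gx)$ for the block of $g^{ij}$;
\item $(x,hx,fx)$ for a product $gh=f$;
\item $(x,gx,hx)$ for an exclusion $\{g,h\}$, and $(x,ghx)$ for its link $\ell$.
\end{itemize}
In an exclusion, $gx\ne hx$. So every control word consists of distinct names and is uniform. This gives (P1) and (P2).

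For each pointer $p$, each name of its sort is copied by $p$ in exactly one tile. Hence name gates and pointer gates can be grouped in complementary pairs.

In each equation, the links on the two sides run over the same multiset of pairs of names as the tile varies. This is immediate for equations with one link on each side. For the others it says that $\{gx,hx\}=\{x,ghx\}$, which is clear if $hx=x$. If instead $hx\ne x$, then $h$ moves both $x$ and $hx$. So $g$ fixes both, and the identity holds again. Thus the link gates also form complementary pairs, which gives (P3).
\end{IEEEproof}

\subsection{From Packings Back to Permutations}\label{sec:sound}

\begin{lem}\label{lem:sound}
If $\G_M$ has $\eta$-packings for all $\eta>0$, then the permutation system has assignments of arbitrarily small error.
\end{lem}
\begin{IEEEproof}
Take $\eta$-packings with $\eta\to0$, and put $\delta=\eta^{1/3}$. In this proof, $o(\cdot)$ refers to $\eta\to0$, and a name means one of the $3n$ name bits of the packing.

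\emph{Step 1: labels.}
Take a maximal family of disjoint sets of at most four names, each set having a joint law more than $\delta$ from uniform. By Pinsker's inequality, each has entropy deficiency at least $\delta^2$. By (P1), the family has at most $\delta n$ sets. Call the names outside these sets \emph{regular}. Any four or fewer regular names have a joint law within $\delta$ of uniform.

Suppose a pointer bit in a tile differs from a regular name with probability at most $\delta$. That name is then unique, and we call it the \emph{target} of the pointer. A tile is \emph{proper} if all its pointers have targets and these targets are distinct.

Call a gate \emph{standard} if it is a name gate of a regular name, or a pointer gate or link gate of a proper tile. Replacing pointers by their targets gives each standard gate a \emph{label}. This is an event of the form $\{N=0\}$, $\{N=1\}$, $\{N=N'\}$ or $\{N\ne N'\}$, for distinct regular names $N,N'$. The gate is open exactly when its label holds, except with probability $2\delta$.

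Call a class \emph{clean} if $\E|O_c-1|\le\delta$. By (P3), $o(Ln)$ classes are not clean. A standard gate is open with probability at least $1/3$, so a class holds at most $3(1+\E|O_c-1|)$ standard gates. Hence only $o(Ln)$ standard gates lie outside clean classes. Two standard gates whose labels are not complementary are open together with probability at least $1/4-5\delta>\delta$. Therefore
\begin{equation}\label{eq:compl}
\text{any two standard gates in a clean class have complementary labels.}
\end{equation}

\emph{Step 2: almost all tiles are proper.}
Let $\beta$ be the number of tiles in which some pointer has no target. Fix pointers $p\ne q$. In each of the other tiles, $z_p=z_q$ has probability at least $1/2-3\delta$, and at least $1-2\delta$ if the two targets coincide. By (P2), the sum of these probabilities over all tiles is at most $(1/2+\eta)n$. So the targets of $p$ and $q$ coincide in at most $\beta+o(n)$ of those tiles. In all, at most $r^2\beta+o(n)$ tiles are improper.

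Let $w=\sum_{p=1}^rw_p$. There are $wLn$ name gates and equally many pointer gates. Let $vL$ of the pointer gates belong to pointers without a target. Then $v\ge4r^2w_0\beta$.

By \eqref{eq:compl}, there are $wLn-o(Ln)$ distinct clean classes that contain a standard name gate. Such a class must contain another gate. By \eqref{eq:compl}, it contains no standard link gate and no second standard name gate. If its only other gate is a pointer gate, then that pointer has a target, because the class is clean. So each of these classes contains at least one of the following:
\begin{itemize}
\item a gate of a pointer with a target;
\item two gates of pointers without a target;
\item a link gate of an improper tile;
\item a name gate of an irregular name.
\end{itemize}
Counting the four possibilities and dividing by $L$ gives
\[
wn-o(n)\le(wn-v)+v/2+w_0r^2\beta+o(n).
\]
Thus $2r^2w_0\beta\le v/2\le r^2w_0\beta+o(n)$. So $\beta=o(n)$, and all but $o(n)$ tiles are proper.

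\emph{Step 3: almost all labels are balanced.}
Now only $o(Ln)$ gates are not standard. By \eqref{eq:compl}, a clean class has at most two standard gates, and a clean class consisting of standard gates is a complementary pair. So all but $o(Ln)$ standard gates lie in complementary pairs. Call a label \emph{balanced} if it is carried by exactly as many gates as its complement. The number of gates with any given label is a multiple of $L$. Hence only $o(n)$ labels are unbalanced.

\emph{Step 4: the permutations.}
Call a regular name $N$ \emph{fine} if $\{N=0\}$ is balanced. All but $o(n)$ names are fine. By \eqref{eq:digits}, for each pointer $p$ of the same sort as a fine name $N$, there is exactly one proper tile in which $p$ has target $N$. For pointers of other sorts there is none.

Identify the names of each sort with $[n]$. For each pointer $p$, extend this partial bijection from tiles to fine names to a permutation $\pi_p$ of $[n]$. For distinct pointers $p,q$ of the same sort, $\pi_p(x)\ne\pi_q(x)$ for all but $o(n)$ tiles $x$. Interpret each link $(p,q)$ as the permutation $\pi_q\pi_p^{-1}$.

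Let $N,N'$ be fine names of sorts $i<j$. Let $a_t$ count the links of sorts $i,j$ on the left of equation $t$ that map $N$ to $N'$. Let $a'_t$ count those on the right. Then $\{N=N'\}$ is the label of $L\sum_t3^ta_t$ gates, and its complement is the label of $L\sum_t3^ta'_t$ gates. Since $a_t,a'_t\le2$, balance implies $a_t=a'_t$ for all $t$. It follows that, at all but $o(n)$ points, the two sides of every equation give the same multiset of images.

Write $\approx$ for agreement outside $o(n)$ points. For each product $gh=f$, its three equations give $g^{23}h^{12}\approx f^{13}$. The products $eg=g$ and $ge=g$ give, for every symbol $g$,
\[
g^{13}\approx e^{23}g^{12},\qquad g^{23}\approx e^{23}g^{12}(e^{12})^{-1}.
\]
Assign to the symbol $g$ the permutation $(e^{12})^{-1}g^{12}$. Then $e$ is the identity, and substitution shows that every product holds outside $o(n)$ points.

For an exclusion $\{g,h\}$, the third equation gives $e^{12}y\in\{g^{12}y,h^{12}y\}$ for all but $o(n)$ points $y$. The first two equations, together with $\pi_q(x)\ne\pi_{q'}(x)$, give $g^{12}y\ne h^{12}y$ for all but $o(n)$ points. So the exclusion also holds outside $o(n)$ points, and the assignment has error $o(1)$.
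\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
If $M$ halts, Lemmas~\ref{lem:perm} and~\ref{lem:complete} give a perfect packing, and Theorem~\ref{thm:rigid}(a) applies. If $P(\G_M,L)$ is lossless for infinitely many $L$, then Theorem~\ref{thm:rigid}(b) and Lemma~\ref{lem:sound} give assignments of arbitrarily small error. By Lemma~\ref{lem:perm}, $M$ halts.
\end{IEEEproof}

The alphabets of our set ups grow with $M$ and $L$, and the relative loss in the non-halting case may be very small. The theorem therefore does not exclude formulas for particular set ups, or an algorithm that approximates $\R$ to within a constant factor. The proof also relies on the target having many independent choice bits. It does not apply to the OT capacity of~\cite{AhlswedeCs13,RaoPr14,SudaWa25}, which concerns a single OT of long strings. Whether that quantity is computable remains open.

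\end{document}
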